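\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}\newcommand{\half}{\tfrac12}
\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\nr}{\mathrm n}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theor}{Theorem}
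\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Generic points of big Hecke algebras and the Bloch--Kato conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be an odd prime which splits completely in a totally real field $F$. The parity conjecture predicts, modulo $2$, the dimension of the $p$-adic Bloch--Kato Selmer group of a Hilbert newform with trivial central character. We determine the dimension itself outside a set of density zero, with a power saving, as the weight or the level at $p$ grows. It is $1$ if the root number is $-1$, and $0$ if the root number is $+1$. There is no condition on the slope, the residual representation or the degree of $F$. For $F=\Q$ we also show that almost all weight $2$ newforms of level $Np^n$ have analytic rank at most one. These forms therefore satisfy the Bloch--Kato conjecture, and the rank of $J_0(Np^n)(\Q)$ is asymptotic to half the dimension.
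\end{abstract}
\maketitle

\section{Introduction}
\subsection{Generic points of the big Hecke algebra}
Johansson and Newton \cite{JN} proved the parity conjecture for Hilbert modular forms of finite slope at an odd, totally split prime $p$, under a local hypothesis when the base field has odd degree. They join a given form to one of parallel weight $2$ by a chain of curves in the eigenvariety. The parity of the Selmer rank can be followed along such a chain, but the rank cannot.

In this paper we replace the eigenvariety by the spectrum of the big Hecke algebra of $\PGL_2$, and we compute the generic Selmer rank on it. Apart from a sparse set, the classical points fall into finitely many families, each indexed by a prime ideal and a vector of signs at the places above $p$. We show that on \emph{every} family the generic rank is the smallest allowed by the root number (Proposition \ref{selmer}). This is an analogue of Greenberg's conjecture for Hida families \cite{Gr}.

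There are two applications. The first gives the Selmer rank of almost all Hilbert modular forms. The local sign theory of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} reduces both root numbers to finding a point of parallel weight $2$ with non-zero central value in each family of root number $+1$. We show that non-vanishing spreads from one member of a family to almost all of them. Families for different primes overlap in large weight, so we can change the prime and remove ramification, in the manner of Khare and Wintenberger \cite{KW}. It is then enough to find one quadratic twist of prime conductor which works for finitely many auxiliary forms at once. We find it by working modulo $2$, building on ideas of Ono--Skinner \cite{OS} and Bella\"iche \cite{Be}.

The second application (Section \ref{sec:one}) is to first derivatives over $\Q$. It uses the $p$-adic formula of Bertolini, Darmon and Prasanna \cite{BDP} to pass from one root number to the other.

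\subsection{The Bloch--Kato conjecture}
Let $F$ be totally real of degree $d\ge1$. Let $\mc A$ be the set of cuspidal automorphic representations of $\PGL_2(\A_F)$ generated by Hilbert newforms of even weights $k=(k_\tau)_{\tau|\infty}$. Put $|k|=\prod(k_\tau-1)$ and $k_{\min}=\min k_\tau$, and write $\eps(\pi)$ for the root number. For each prime $p$ fix $\iota_p:\mathbb C\cong\ol\Q_p$. Let $V_\pi$ be the $p$-adic Galois representation of $\pi$, normalised to have cyclotomic determinant.

\begin{conjecture}\label{BK}
For $\pi\in\mc A$ we have $\dim H^1_f(F,V_\pi)=\ord_{s=1/2}L(\pi,s)$.
\end{conjecture}

The parity conjecture is this equality modulo $2$. We consider the stronger property
\begin{equation}\label{star}
\begin{cases}
\dim H^1_f(F,V_\pi)=1&\text{if }\eps(\pi)=-1,\\
\dim H^1_f(F,V_\pi)=0=\ord_{s=1/2}L(\pi,s)&\text{if }\eps(\pi)=+1.
\end{cases}
\end{equation}
Our main theorem is proved in Section \ref{sec:selmer}.

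\begin{theorem}\label{main}
Let $p$ be an odd prime which splits completely in $F$, and fix an ideal $\mf n$.
\begin{enumerate}
\item Property \eqref{star} holds for all but $O(|k|/k_{\min})$ of the $\pi\in\mc A$ of conductor $\mf n$ and weight $k$.
\item Fix $k$ as well, and suppose that $\mf n$ is prime to $p$. Then \eqref{star} holds for all but $O(p^{(2d-1)n})$ of the $\pi\in\mc A$ of conductor $\mf np^{2n}$ and weight $k$.
\end{enumerate}
\end{theorem}

The total numbers of forms have order $|k|$ and $p^{2dn}$, as $k_{\min}$ and $n$ grow. For $F=\Q$, part (1) says that the number of exceptions in each weight is bounded. In weight $2$ we can also compute the analytic rank for both signs.

\begin{theorem}\label{rankone}
Let $p$ be an odd prime and fix $N$ prime to $p$. All but $O(p^{n/2})$ of the newforms of weight $2$ and level $\Gamma_0(Np^n)$ have analytic rank at most one, and satisfy Conjecture \ref{BK} at every prime. Moreover
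\[\rk J_0(Np^n)(\Q)\sim\half\dim J_0(Np^n)\qquad(n\to\infty).\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The closest earlier results are the parity theorems of \cite{JN}, of \cite[Thm.~1.11]{BKNO} (any slope, irreducible residual representation) and of \cite[Thm.~C]{N3} (parallel weight $2$). Parity also holds for the exceptional forms in Theorem \ref{main}; see Remark \ref{parity}. As far as we know, Selmer rank one was not known for a positive proportion of forms of large weight, even over $\Q$.
\item Analytic methods give a positive proportion of non-zero central values \cite{IS,BF,WYZ}. See \cite{Prop} for recent work on such proportions. The asymptotic in Theorem \ref{rankone} is the one predicted by Brumer \cite{Bru}. In prime level, the rank is at least $7/16-o(1)$ times the dimension \cite{KM}.
\item The bound in Theorem \ref{main}(1) is sharp for quadratic $F$. If $k\equiv2\pmod4$, the base change of every level one eigenform of weight $k$ has root number $+1$ and central value zero.
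\item When $\eps(\pi)=-1$, we do not determine the analytic rank outside the setting of Theorem \ref{rankone}. For such $\pi$, \eqref{star} gives the inequality $\le$ in Conjecture \ref{BK}, with equality exactly when $L'(\pi,\half)\ne0$.
\end{enumerate}
\end{remark}

\section{Classical points of the big Hecke algebra}
\subsection{Notation}\label{notation}
Call a prime \emph{split} if it is odd and splits completely in $F$. Let $p$ be split, and use $\iota_p$ to match the infinite places with the places $v|p$. Put $G_v=\PGL_2(F_v)$ and $G=\prod_{v|p}G_v$. Let $K_0=\prod_{v|p}\PGL_2(\Z_p)$, with principal congruence subgroups $K_n$. Let $E/\Q_p$ be a finite extension, enlarged when necessary, with ring of integers $\OO$. The ring $\Lambda=\OO[[K_1]]$ is a Noetherian domain, with skew field of fractions $\mc D$. The words `rank' and `torsion' will refer to $\Lambda$. Put $W_k=\bigotimes_v\mathrm{Sym}^{k_v-2}\otimes\det^{1-k_v/2}$.

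Let $B/F$ be a quaternion algebra which is split at all finite places and at exactly $\delta\in\{0,1\}$ infinite places, where $\delta\equiv d\pmod 2$. Put $\mathbf G=B^\times/F^\times$. Fix a tame level $K^p$ with $K^pK_0$ neat. Let $S$ be a finite set of places containing those above $2p\infty$ and those where $K^p$ is not $\PGL_2(\OO_{F,w})$. Let $\mc A(K^p)$ be the set of $\pi\in\mc A$ with a non-zero $K^p$-fixed vector. With $K_\infty$ maximal compact connected, put
\[X_n=\mathbf G(F)\backslash\mathbf G(\A_F)/K^pK_nK_\infty,\qquad \widetilde H_i=\varprojlim_nH_i(X_n,\OO),\qquad M=\widetilde H_\delta.\]
Then $\Pi=\Hom^{\rm cts}(M,E)$ is an admissible unitary Banach representation of $G$. Let $\T$ be the closed $\OO$-algebra of endomorphisms of $M$ generated by the Hecke operators $T_w$ for $w\notin S$.

The locally algebraic vectors in $\Pi$ are $\bigoplus_k\varinjlim_nH^\delta(X_n,W_k)\otimes W_k$ \cite{Em}. A form $\pi\in\mc A(K^p)$ contributes $2^\delta\dim(\pi^{p\infty})^{K^p}$ copies of $\pi_p\otimes W_k$, and this number is bounded in terms of $K^p$. The rest comes from characters (if $\delta=0$) or Eisenstein series (if $F=\Q$). We regard $\pi$ as a point of $\Spec\T$, and write $\Pi[\pi]$ for its eigenspace.

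\begin{lemma}\label{tf}
The $\Lambda$-module $M$ is finitely generated and torsion free.
\end{lemma}
\begin{proof}
The $\widetilde H_i$ are computed by a complex of finite free $\Lambda$-modules. If $\delta=0$ then $M$ is free. If $F=\Q$ then $X_1$ is homotopy equivalent to a graph, so $M$ lies in a free module. Otherwise $X_1$ is a closed surface, and Poincar\'e duality gives an exact sequence $0\to\mathrm{Ext}^1_\Lambda(\widetilde H_0,\Lambda)\to M\to\Hom_\Lambda(M,\Lambda)$. The first group vanishes, because $\widetilde H_0$ is finite over $\OO$ and $\dim K_1\ge3$.
\end{proof}

The \emph{sign vector} $s(\pi)\in\{\pm1\}^d$ is defined by $s_v(\pi)=(-1)^{k_v/2-1}\eps(\pi_v)$. Thus
\begin{equation}\label{root}
\eps(\pi)=(-1)^d\prod_{v|p}s_v(\pi)\prod_{w\nmid p\infty}\eps(\pi_w).
\end{equation}
Let $C_v\cong\Q_{p^2}^\times/\Q_p^\times$ be an unramified non-split torus in $\PGL_2(\Z_p)$, and put $C=\prod C_v$. For $n\ge2$ we use two standard series of irreducible representations of $\PGL_2(\Z/p^n)$ (see \cite{BH}).

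The \emph{principal types} have dimension $(p+1)p^{n-1}$. They are indexed by the characters of $\Z_p^\times$ of conductor $p^n$, up to inversion, and occur only in the corresponding principal series.

The \emph{cuspidal types} have dimension $(p-1)p^{n-1}$. They are indexed by the characters $\theta$ of $C_v$ of conductor $p^n$, up to inversion. Such a type occurs only in the supercuspidal representation whose parameter is induced from the unramified quadratic twist of $\theta$. This representation has conductor $p^{2n}$. By the Fr\"ohlich--Queyrut formula, its root number is $(-1)^n\theta(j)$, where $j\in C_v$ has order $2$.

\subsection{Multiplicities}
We count by means of Iwasawa modules, as in \cite{CE,Fu}. We use two kinds of representations $W$ of $K_0$ over $\ol\Q_p$, each with an error term $e(W)$:
\begin{itemize}
\item[(a)] direct summands of $W_k\otimes\ol\Q_p[K_0/K_n]$ with $k$ fixed, and $e(W)=p^{(3d-1)n}$;
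\item[(b)] $W_k\otimes\sigma$ with $\sigma$ smooth, finite-dimensional and fixed, and $e(W)=|k|/k_{\min}$.
\end{itemize}
For a finitely generated $\OO[[K_0]]$-module $N$, let $h(N,W)$ be the dimension of the coinvariants $(N\otimes W)_{K_0}$. So $h(M,W)=\dim\Hom_{K_0}(W,\Pi\otimes\ol\Q_p)$. Let $m(\pi,W)$ be the contribution of $\pi$ to this number. Characters and Eisenstein series contribute $O(e(W))$, as one sees by counting components and cusps.

\begin{lemma}\label{rank}
We have $h(N,W)=[K_0:K_1]^{-1}\rk N\cdot\dim W+O(e(W))$.
\end{lemma}
\begin{proof}
Suppose first that $N$ is torsion, and hence so is its tensor product with a lattice in a fixed representation. In case (a) we apply Harris's theorem that the $K_n$-coinvariants of a torsion module have $\OO$-rank $O(p^{(3d-1)n})$ \cite{Ha}. In case (b) we apply Fu's theorem that $\dim(N\otimes W_k)_{K_1}$ is bounded by a multilinear polynomial in $k$ of degree at most $d-1$ \cite[Thm.~1.4]{Fu}.

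Since $K_0$ has no non-trivial finite normal subgroup, $\OO[[K_0]]$ is a prime ring \cite{AB}. Its ring of fractions $\mc D\otimes_\Lambda\OO[[K_0]]$ is therefore simple Artinian. So for any $N$ there are $a\ge1$, $b\ge0$ and maps in both directions between $N^a$ and $\OO[[K_0]]^b$ with torsion cokernels. As $h(\OO[[K_0]],W)=\dim W$, the lemma follows.
\end{proof}

Consider the part of $\ol\Q_p[K_0/K_n]$ made of products of principal types. It has dimension $\gg p^{3dn}$. The same is true for products of cuspidal types with prescribed root numbers.

\begin{lemma}\label{dense}
The smooth vectors coming from those $\pi\in\mc A(K^p)$ which have parallel weight $2$ and contain a principal type at every $v|p$ span a dense subspace of $\Pi$.
\end{lemma}
\begin{proof}
Let $M'\subset M$ be their annihilator. For the first of the summands $W$ just described, we have $h(M/M',W)=h(M,W)+O(e(W))$. By Lemma \ref{rank} the module $M'$ has rank zero. It vanishes by Lemma \ref{tf}.
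\end{proof}

Hence $\T$ is the inverse limit of the Hecke algebras of parallel weight $2$ cusp forms of level $K^pK_n$. It carries a two-dimensional pseudorepresentation of $G_{F,S}$, which specialises to that of $V_\pi$ at each $\pi$. It is semi-local, because $M$ is finitely generated. It is Noetherian, because its local factors are quotients of pseudodeformation rings \cite{Ch}.

\subsection{Thin sets}
\begin{proposition}\label{count}
There is a finite set $\mc P\subset\Spec\T[1/p]$ such that, for every constructible $Y\subset\Spec\T$,
\[\sum_{\pi\in Y}m(\pi,W)=c(Y)\dim W+O(e(W)),\]
where $c(Y)>0$ if $Y$ meets $\mc P$, and $c(Y)=0$ otherwise.
\end{proposition}
\begin{proof}
Write $\mc D\otimes_\Lambda M$ as a sum of indecomposable $\mc D\otimes\T$-modules. By Fitting's lemma, each element of $\T$ is nilpotent or invertible on each summand. The elements nilpotent on a given summand form a prime ideal. Let $\mc P$ be the set of these primes.

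We may assume that $Y=V(I)\setminus V(b)$, and replace $b$ by a high power. Put $N_1=M/IM$ and $N_2=N_1/bN_1$. Then $\rk N_1>\rk N_2$ exactly when some summand has $I$ nilpotent and $b$ invertible, that is, when $Y$ meets $\mc P$. Since $\T$ acts semisimply on cusp forms, the sum in question is $h(N_1,W)-h(N_2,W)+O(e(W))$. Now apply Lemma \ref{rank}.
\end{proof}

\begin{definition}
A subset of $\mc A(K^p)$ is \emph{thin} if it lies in a constructible set disjoint from $\mc P$. A subset of $\mc A$ is \emph{negligible} if it has $o(|k|)$ members of weight $k$ as $k_{\min}\to\infty$.
\end{definition}

\begin{corollary}\label{thin}
Let $Y$ be a constructible set meeting $\mc P$, and let $s\in\{\pm1\}^d$.
\begin{enumerate}
\item A thin set has $O(|k|/k_{\min})$ members of weight $k$ and bounded conductor. It has $O(p^{(2d-1)n})$ members of fixed weight with conductor exponent at most $2n$ at every $v|p$.
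\item $Y$ contains a $\pi$ of parallel weight $2$ with $s(\pi)=s$ and a cuspidal type at every $v|p$.
\item If $\sigma:K_0\to\{\pm1\}$ is a character, the set of $\pi\in Y$ with $\sigma\subset\pi_p$ and $s(\pi)=s$ is not negligible.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take $W=W_k\otimes\ol\Q_p[K_0/K_n]$ with $n$ or $k$ fixed. The second bound then follows from $\dim\pi_p^{K_n}\ge((p-1)p^{n-1})^d$. To see this inequality, translate the new vector of $\pi_v$ by $\mathrm{diag}(p^n,1)$. The result is fixed by $K_n$, and its Kirillov function is nowhere zero on $p^{-n}\Z_p^\times$. So it has at least $(p-1)p^{n-1}$ non-zero eigencomponents under the integral upper unipotent matrices.

For (2), take the summand made of cuspidal types described before Lemma \ref{dense}. For (3), take $W_k\otimes\sigma$. If $\sigma\subset\pi_p$, then $\eps(\pi_v)$ depends only on $\sigma$, so we can arrange $s(\pi)=s$ by choosing $k$ modulo $4$.
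\end{proof}

\subsection{Local--global compatibility}
Let $V$ be a two-dimensional, absolutely irreducible representation of $G_{\Q_p}$ with cyclotomic determinant. We write $\Pi(V)$ for the corresponding irreducible Banach representation of $\PGL_2(\Q_p)$. Its semisimplified reduction is either irreducible and supersingular, or contained in
\begin{equation}\label{reduction}
\Ind(\chi_1\otimes\chi_2\omega^{-1})^{\rm ss}\oplus\Ind(\chi_2\otimes\chi_1\omega^{-1})^{\rm ss},
\end{equation}
where $\omega$ is the mod $p$ cyclotomic character \cite[Thms.~1.1, 1.4]{CDP}.

We also use the following results of \cite[Thms.~1.2, 1.3 and \S6]{PT}. The local pseudodeformation ring $R_v$ with cyclotomic determinant acts functorially on the corresponding block of locally finite representations. The endomorphism ring of a projective generator $P$ of the dual category is finite over $R_v$. A Banach representation of finite length which is killed by the prime of $R_v$ attached to $V$ is a direct sum of copies of $\Pi(V)$.

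\begin{proposition}\label{lgc}
\begin{enumerate}
\item For a maximal ideal $\mf m\subset\T$, the dual of $M/\mf mM$ has finite length. Its constituents are tensor products of irreducible representations of the $G_v$.
\item If $V_{\pi,v}=V_\pi|_{G_{F_v}}$ is absolutely irreducible, then the continuous $G_v$-maps $\Pi[\pi]\to\Pi(V_{\pi,v})$ separate points.
\end{enumerate}
\end{proposition}
\begin{proof}
We follow Pan \cite[\S3.5]{Pan}. For $\pi$ as in Lemma \ref{dense}, the universal unitary completion of $\pi_v$ is $\Pi(V_{\pi,v})$ \cite{BB} or, in the ordinary case, a continuous principal series \cite{BE}. In both cases $R_v$ acts on it through $\tr V_{\pi,v}$. By density, $M_{\mf m}$ lies in the block attached to $\mf m$, and $R_v$ acts on it through the natural map $R_v\to\T_{\mf m}$.

So the dual of $M/\mf mM$ is killed by the maximal ideal of $R_v$. Since $\mathrm{End}(P)$ is finite over $R_v$, its $G_v$-socle filtration is finite. Each graded piece is a finite sum of terms $\tau\otimes\tau'$, with $\tau$ irreducible and $\tau'$ an admissible representation of the other factors. Part (1) follows by induction on the number of factors.

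Let $\mf p\subset R_v$ be the prime attached to $V_{\pi,v}$. The fibre of $M$ at $\pi$ is a quotient of a product of copies of $P/\mf pP$. The Banach dual of $P/\mf pP$ has finite length, so it is a sum of copies of $\Pi(V_{\pi,v})$. This gives (2).
\end{proof}

\section{Central values}
\subsection{Torus invariants}
In this subsection we work at one place and drop it from the notation. Related branching laws are studied in \cite{Mo,CW}; we give a direct proof of the bound we need.

\begin{proposition}\label{local}
Let $\tau$ be an irreducible smooth $\ol\F_p$-representation of $\PGL_2(\Q_p)$. Then $\dim\tau^C\le2$, and $\dim\tau^C\le1$ unless $\tau$ is supersingular. For $V$ as above, $\dim\Pi(V)^C\le2$.
\end{proposition}
\begin{proof}
We have $C\cong\Z/(p+1)\times\Z_p$, so $H^1(C,-)$ is isomorphic to the functor of coinvariants. The group $C$ acts simply transitively on $\mathbb P^1(\Q_p)$. So a principal series has one-dimensional $H^0$ and no $H^1$. It follows that a twist of the Steinberg representation also has one-dimensional invariants.

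A supersingular $\tau$ has the form $I/\mc TI$. Here $I$ is compactly induced from an irreducible representation $\sigma$ of $K_0$, and $\mc T$ is the Hecke operator, which is injective \cite{BL,Br}. Write $I=\bigoplus I_n$ according to the distance from the base vertex of the tree, and $\mc T=\mc T^++\mc T^-$ with $\mc T^\pm I_n\subset I_{n\pm1}$. The group $C$ is transitive on each sphere. For $n\ge1$, the stabiliser of a vertex at distance $n$ is $C\cap K_n$. It acts on the copy of $\sigma$ at that vertex through the Sylow $p$-subgroup $U\subset\PGL_2(\F_p)$ fixing the inward edge. Hence $I_n^C$ and $(I_n)_C$ are lines for $n\ge1$. As $\mc T$ is injective, this shows that $\dim I^C/\mc TI^C\le1$.

Along an outward edge, with Sylow subgroup $U'\ne U$, the image of $\mc T^-$ is $\sigma^{U'}$, which maps onto $\sigma_U$. So $\mc T^-:(I_{n+1})_C\to(I_n)_C$ is bijective for $n\ge1$. It is surjective for $n=0$, since $\sigma$ is irreducible. An element $(u_n)$ of $I_C$ killed by $\mc T$ is therefore determined by $u_0$ and $u_1$, and $\mc T^-u_1=0$. So this kernel has dimension at most $\dim(I_1)_C=1$. The long exact sequence gives $\dim\tau^C\le2$.

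Now $\dim\Pi(V)^C$ is at most the dimension of the invariants in the reduction of any lattice. By \eqref{reduction}, we are done unless a constituent is a character trivial on $C$. There is at most one such constituent, and after twisting we may assume it is trivial. Choose a lattice whose reduction has socle $1$. (Its dual is the image of a non-zero map from the projective envelope of $1$ to the dual of any lattice.) The reduction contains a non-split extension $0\to1\to\mc E\to\tau\to0$ with $\tau$ irreducible. Since $\SL_2(\Q_p)$ is perfect, $\tau$ is not a character. So $\tau$ is a twist of the Steinberg representation, or $p\ge5$ and $\tau=\Ind(\omega\otimes\omega^{-1})$. It suffices to show that $\dim\mc E^C=1$.

If not, then $1\to\mc E_C$ is injective, so $\mc E$ splits over $C$ and over every conjugate of $C$. Let $\sigma\ne1$ be an irreducible $K_0$-subrepresentation of $\tau$, and let $\mc E_\sigma$ be its preimage. The $K_0$-conjugates of $C\cap K_1$ generate $K_1$ topologically, so $K_1$ acts trivially on $\mc E_\sigma$. Some $G$-conjugate of $C\cap K_1$ lies in $K_0$ and maps onto a Sylow $p$-subgroup of $K_0/K_1$. Hence $\mc E_\sigma$ splits over $K_0$, and $\Hom_{K_0}(\sigma,\mc E)=\Hom_{K_0}(\sigma,\tau)$ is a line. So $\mc E$ is a quotient of $I/(\mc T-\mu)I$ for some $\mu\ne0$. By \cite{BL}, this representation has length at most two, and has a trivial subrepresentation only if it is $\Ind(1)$. But then $\dim\mc E^C=1$, a contradiction.
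\end{proof}

\subsection{Families}\label{families}
For a quadratic character $\eta$, put $\eps_w(\pi,\eta)=\eps(\pi_w)\eps(\pi_w\otimes\eta_w)\eta_w(-1)$. This sign is $+1$ if $\eta_w$ is trivial or $\pi_w$ is unramified. It is also $+1$ if $\eta_w$ is unramified and $\pi_w$ has even conductor exponent. It is $-1$ if $w$ is real and $\eta_w\ne1$, or if $\pi_w$ contains a cuspidal type and $\eta_w$ is ramified. We will use three results.
\begin{itemize}
\item[(FH)] Prescribe $\eta$ at finitely many places, including the infinite ones and those where $\pi$ ramifies. This determines $\eps(\pi\otimes\eta)$. Then $L(\pi\otimes\eta,s)$ has central order of vanishing at most one for infinitely many such $\eta$ \cite[Thm.~B]{FH}.
\item[(W)] Let $D$ be a quaternion algebra containing the field cut out by $\eta$. The toric period is non-zero on the Jacquet--Langlands transfer $\pi^D$ if and only if $L(\pi,\half)L(\pi\otimes\eta,\half)\ne0$ and $D$ ramifies exactly where $\eps_w(\pi,\eta)=-1$ (Waldspurger, Tunnell, Saito; see \cite[\S1.4]{YZZ}).
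\item[(P)] If $\pi_v$ has even conductor exponent, then $\pi_v^{C_v}$ is a line, on which the Weyl element of $C_v$ acts by $\eps(\pi_v)$ \cite[Thm.~4]{Pr}.
\end{itemize}

Call $\pi$ \emph{distinguished} if its conductor exponent is even at every $v|p$. By (P), the Weyl group $\{\pm1\}^d$ of $C$ then acts on the line $(\pi_p\otimes W_k)^C$ through $s(\pi)$.

Decompose the coinvariants under the Weyl group as $M_C=\bigoplus_sM^s$. By Propositions \ref{lgc}(1) and \ref{local} and Nakayama's lemma, each $M^s$ is a \emph{finitely generated} $\T$-module. Its fibre at $\pi$ is dual to the $s$-eigenspace $\Pi[\pi]^{C,s}$.

For each $\mf q\in\mc P$ choose a dense affine open $U_{\mf q}\subset\Spec(\T/\mf q)[1/p]$ such that:
\begin{itemize}
\item it contains no other element of $\mc P$, and the restriction of each $M^s$ to it is free;
\item $V_{\pi,v}$ is absolutely irreducible for all $\pi\in U_{\mf q}$ and $v|p$;
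\item $\eps(\pi_w)$ is independent of $\pi\in U_{\mf q}$, for each $w\nmid p\infty$.
\end{itemize}
The second condition is open, and holds at some point by Corollary \ref{thin}(2). The third is the constancy of local root numbers in families \cite[\S2.2]{N2}. The forms lying in no $U_{\mf q}$ make up a thin set.

\begin{definition}
The \emph{family} $\mc X(\mf q,s)$ is the set of distinguished $\pi\in U_{\mf q}$ with $s(\pi)=s$. By \eqref{root}, the root number is constant on it. The family is \emph{even} if this constant is $+1$.
\end{definition}

\begin{lemma}\label{alg}
If $\pi\in\mc X(\mf q,s)$, then every vector in $\Pi[\pi]^{C,s}$ is locally algebraic.
\end{lemma}
\begin{proof}
By Corollary \ref{thin}(2), each $M^{s'}$ has a non-zero fibre on $U_{\mf q}$. By freeness, $\Pi[\pi]^{C,s'}\ne0$ for every $s'$. By Proposition \ref{lgc}(2), both eigenspaces of the Weyl element on $\Pi(V_{\pi,v})^{C_v}$ are non-zero. By Proposition \ref{local} they are lines. The $s_v$-line contains a non-zero image of $(\pi_p\otimes W_k)^C$, so it is locally algebraic. By Proposition \ref{lgc}(2) again, its annihilator in $\OO[[\PGL_2(\Z_p)]]$ kills $\Pi[\pi]^{C,s}$. This holds for all $v|p$, which proves the lemma.
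\end{proof}

\begin{proposition}\label{spread}
Let $\chi$ be a Hecke character with $\chi^2=1$ which is trivial at all $v|p$. If $L(\pi\otimes\chi,\half)\ne0$ for one member $\pi$ of a family, then the same holds for all members outside a thin set.
\end{proposition}
\begin{proof}
Let $\pi_0\in\mc X(\mf q,s)$ be the given member. Consider quadratic characters $\eta$ which are unramified and non-trivial at each $v|p$, and non-trivial where $B$ ramifies. We ask that $\eta$ be trivial at the remaining infinite place, if there is one, and at the other places where $\pi_0\otimes\chi$ ramifies. Then $\eps_w(\pi_0\otimes\chi,\eta)=-1$ exactly where $B$ ramifies, so $\eps(\pi_0\otimes\chi\eta)=1$. Let $\mathbf T\subset\mathbf G$ be the corresponding torus, and let $\nr$ be the reduced norm. By (FH) and (W), we can choose $\eta$ so that
\begin{equation}\label{period}
\varphi\mapsto\int_{\mathbf T(F)\backslash\mathbf T(\A_F)}\varphi(tg)\chi(\nr t)\,dt
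\end{equation}
is non-zero on $\pi_0^B$, for any $g\in\mathbf G(\A_F)$. This functional is a product of local ones. Choose $g$ with $g_p^{-1}\mathbf T(F_p)g_p=C$, and such that the functional is non-zero on the $K^pC$-fixed vectors. At a compact infinite place, the vector fixed by the torus is a test vector. At a split infinite place, we take $g$ to diagonalise the torus. The vectors of weight $\pm k_\tau$ are then test vectors, their local periods being values of the Gamma function.

The maps $t\mapsto tg$ from $\mathbf T(F)\backslash\mathbf T(\A_F)$ to $X_n/C$, and the function $\chi\circ\nr$, all factor through one quotient $Z$. This is a finite set if $\delta=0$, and a finite union of oriented circles if $\delta=1$. Weighting its components by $\chi\circ\nr$ gives a class $z\in\varprojlim_nH_\delta(X_n/C,\OO)$. If $\delta=0$ this group is $M_C$, and we put $e=1$ and $x=z$. If $\delta=1$ there is an exact sequence
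\[M_C\to\varprojlim_nH_1(X_n/C,\OO)\to H_1(C,\widetilde H_0).\]
For suitable $w\notin S$, of norm $q_w$, the element $e=T_w-q_w-1$ kills $\widetilde H_0$. It vanishes at no cusp form. Let $x\in M_C$ be a lift of $ez$.

A $C$-invariant locally algebraic vector in $\Pi[\pi]$ has the form $c\otimes u$, with $c\in H^\delta(X_n/C,W_k)$ and $u\in W_k^C$. Modulo any power of $p$, it is the pullback of the class $\langle c,u\rangle$ with constant coefficients on $X_m/C$, for large $m$. So $x$ takes the value $e(\pi)\int_Z\chi\cdot\langle c,u\rangle$ on it. By the Eichler--Shimura isomorphism, this integral is, up to a non-zero constant, the period \eqref{period} of the form in $\pi^B$ determined by $c$ and the archimedean vectors above.

Hence the component $x^s\in M^s$ is non-zero at $\pi_0$. It is a section of a free module on $U_{\mf q}$, so it vanishes only on a proper closed subset, which is thin. At any other $\pi\in\mc X(\mf q,s)$, Lemma \ref{alg} shows that $x$ is non-zero on a locally algebraic vector. Then \eqref{period} is non-zero on $\pi^B$, and we conclude by (W).
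\end{proof}

\subsection{Twists of prime conductor}
Let $\Sigma$ be a finite set of places of $F$ which contains those above $2\infty$ and generates the class group. Let $F_\Sigma$ be the compositum of the quadratic extensions of $F$ unramified outside $\Sigma$. Let $Q$ be the set of places above a split prime. We assume that these places lie outside $\Sigma$ and split in $F_\Sigma$.

\begin{proposition}\label{twist}
Let $\pi\in\mc A$ have parallel weight $2$ and root number $+1$. Suppose it is unramified outside $\Sigma\cup Q$ and contains a cuspidal type at every $v\in Q$. Let $R$ be a finite set of places disjoint from $\Sigma\cup Q$. Then there are a finite Galois extension $\Omega/F$ containing $F_\Sigma$ and an element $g\in\Gal(\Omega/F_\Sigma)$ such that:
\begin{enumerate}
\item $\Omega$ is unramified at $R$, and its largest subextension unramified outside $\Sigma$ is $F_\Sigma$;
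\item for almost every prime $\mf l$ with Frobenius conjugate to $g$, there is a quadratic character $\chi$ of conductor $\mf l$, trivial at $\Sigma\cup Q$, with $L(\pi\otimes\chi,\half)\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: toric periods.} Choose a totally odd quadratic character $\eta$, unramified at $R$, such that $\pi'=\pi\otimes\eta$ has non-zero central value. This is possible by (FH), since we can adjust the root number at a place of $Q$. Let $\Sigma_1$ be the union of $\Sigma\cup Q$ and the places where $\eta$ ramifies. By (FH) there is a quadratic $\chi_1$, trivial at $\Sigma_1$, with $L(\pi\otimes\chi_1,\half)\ne0$. Let $F(\sqrt{-\xi_1})$ be the field of $\eta\chi_1$. By (W), its toric period is non-zero on $\pi'^D$, for a totally definite $D$ which is split outside $\Sigma_1$.

Write hats for finite adelic points, and $D^0$ for the elements of trace zero. Fix a non-zero $\varphi\in\pi'^D$ with algebraic values which is spherical outside $\Sigma_1$. Consider $\Q$-valued Schwartz functions $\phi=\bigotimes\phi_w$ on $\widehat D^0$. For $w\notin\Sigma_1$, we take $\phi_w$ to be the characteristic function of the integral matrices. For finite $w\in\Sigma_1$, we require $\phi_w$ to be supported where $\nr(y)\in\xi_1F_w^{\times2}$. For $\xi\in F$ and $a\in\widehat F^\times$, put
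\[c(\xi,a)=\int_{D^\times\widehat F^\times\backslash\widehat D^\times}\varphi(x)\sum_{y\in D^0,\ \nr(y)=\xi}\phi(ax^{-1}yx)\,dx,\]
using a rational Haar measure. The elements $y$ form at most one conjugacy class. So $c(\xi,a)$ unfolds to the integral of $\phi(ax^{-1}yx)$ against the period of $\varphi(\,\cdot\,x)$ over the torus of $F(\sqrt{-\xi})$.

We can choose $\phi$ so that $c(\xi_1,a)\ne0$ for some $a$. Indeed, at $w\in\Sigma_1$ the conjugacy class of $y$ is closed, so $\phi_w$ can restrict to any locally constant, compactly supported function on it. At $w\notin\Sigma_1$, the orbits of the torus on the tree are classified by a conductor, and $\phi_w(a_wx^{-1}yx)$ cuts out the vertices with conductor below a bound given by $a_w$. So a linear combination over $a$ isolates one double coset on which the period is non-zero. Passing to an eigencomponent, we may assume that $\phi_w(-y)=\epsilon_w\phi_w(y)$ for signs $\epsilon_w$. Necessarily $\prod\epsilon_w=1$.

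The numbers $c(\xi,a)$ lie in a number field and have bounded denominators. In this proof, let $(\OO,\mf m)$ be the ring of integers of a large finite extension of $\Q_2$. Using $\iota_2$, scale $\varphi$ so that all $c(\xi,a)$ lie in $\OO$ and some $c(\xi_0,a_0)$ is a unit. Put $\nu=\xi_0a_0^2$. Outside $\Sigma_1$ it generates an integral ideal $\mf a_0$.

Suppose that $\mf l\notin\Sigma_1$ and that $\xi a^2$ is a unit at $\mf l$. The vertices at which $ay$ is integral form an apartment or a point. Those at which $\varpi_{\mf l}ay$ is integral form its neighbourhood of radius one. Applying the adjacency operator, and writing $t_{\mf l}$ for the Hecke eigenvalue of $\pi$, we obtain
\begin{equation}\label{hecke}
c(\xi,\varpi_{\mf l}a)\equiv(t_{\mf l}+1)\,c(\xi,a)\pmod{\mf m}.
\end{equation}

\emph{Step 2: a trace formula.} Let $R'$ be the union of $R$ and the primes dividing $\mf a_0$. By Chevalley's theorem on congruence subgroups of units, the closure of $F^\times$ in $\widehat F^\times$ meets $\mu_2(\widehat F)\prod_{w\in R'}\OO_{F,w}^\times$ only in $\pm1$. So there is a character $\psi$ of $\widehat F^\times/F^\times$ of $2$-power order, unramified at $R'$, with $\psi_w(-1)=\epsilon_w$ for all $w$. Let $\Sigma_2$ be the union of $\Sigma_1$ and the places where $\psi$ ramifies.

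Define $\Phi$ on $\widehat D=\widehat F\oplus\widehat D^0$ by $\Phi(t+y)=1_{\widehat\OO_F}(t)\phi(y)$. Let $\mf a$ be an integral ideal prime to $\Sigma_2$. Say that a finite idele has \emph{type} $\mf a$ if it equals $\nu$ at $\Sigma_2$ and generates $\mf a$ elsewhere. Define $f_{\mf a}$ on $\widehat D^\times$ by $f_{\mf a}(z\gamma)=\psi(z)^{-1}\Phi(\gamma)$ when $z\in\widehat F^\times$ and $\nr(\gamma)$ has type $\mf a$, and by zero elsewhere. This is well defined by the choice of $\psi$.

Consider the functions on $D^\times\backslash\widehat D^\times$ with central character $\psi$, of a level which is small at $\Sigma_2$ and maximal elsewhere. On this space $f_{\mf a}$ acts as $f_{(1)}T_{\mf a}$. Let $\mc H$ be the $\OO$-algebra spanned by the operators $T_{\mf a}$. For $T\in\mc H$ put $\lambda(T)=2\tr(\varphi f_{(1)}T)$, where $\varphi$ acts by multiplication. Then
\[\lambda(T_{\mf a})=2\int\varphi(x)\sum_{\gamma\in D^\times/F^\times}f_{\mf a}(x^{-1}\gamma x)\,dx.\]
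This is zero unless $\xi a^2$ has type $\mf a$ for some totally positive $\xi$ and some $a$. Such a $\xi$ is unique up to squares, because $F$ has no unramified quadratic extension split at $\Sigma$. Each class which contributes thus has exactly two representatives $t+y$ of norm $\xi$. Pairing $t$ with $-t$, we get
\begin{equation}\label{trace}
\lambda(T_{\mf a})=\psi(a)\sum_{t\in F,\ at\in\widehat\OO_F}c(\xi-t^2,a)\equiv c(\xi,a)\pmod{\mf m}.
\end{equation}
In particular $\lambda$ takes values in $\OO$, and its reduction $\ol\lambda$ is non-zero on $T_{\mf a_0}$.

\emph{Step 3: a Galois representation.} Let $\ol{\mc H}$ be the quotient of $\mc H$ by the largest ideal killed by $\ol\lambda$. The algebra $\mc H$ carries a two-dimensional determinant of $G_{F,\Sigma_2}$, in the sense of \cite{Ch}. By Chebotarev's theorem, it is spanned by the $T_{\mf a}$ with $\mf a$ prime to any given $\mf l$. Since $T_{\mf l^2}\equiv T_{\mf l}^2+1$, the congruences \eqref{hecke} and \eqref{trace} show that $T_{\mf l}^2=t_{\mf l}$ in $\ol{\mc H}$. So $\ol{\mc H}$ is local, and its residual representation $\ol\rho$ is a Frobenius twist of the mod $2$ representation of $\pi$.

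At $v\in Q$, the representation $\ol\rho$ is induced from a wildly ramified character of the unramified quadratic extension, conjugate to its inverse. So it is locally irreducible, and inertia has non-trivial image of odd order. If $\ol\rho$ were dihedral, its quadratic field would lie in $F_\Sigma$ and hence split at $v$, contradicting local irreducibility. By Dickson's theorem, the image of $\ol\rho$ is a simple group $\SL_2(\F_{2^r})$. By \cite[Thm.~2.22]{Ch}, there is a representation $\rho:G_{F,\Sigma_2}\to\SL_2(\ol{\mc H})$ with $\tr\rho(\mathrm{Frob}_{\mf l})=T_{\mf l}$. Let $\Gamma$ be its image, and let $\Omega$ be the compositum of $F_\Sigma$ and the field cut out by $\rho$. It is unramified at $R$.

Take $\tau\ne1$ of odd order in the image of inertia at $v$. We may assume that $\tau=\mathrm{diag}(\zeta,\zeta^{-1})$ with $\zeta\in\OO/\mf m$. Let $\Gamma'$ be its normal closure in $\Gamma$, and let $P$ be the kernel of reduction on $\Gamma$, which is a $2$-group. Then $\Gamma=\Gamma'P$ by simplicity, and $P=[P,\tau]P^\tau$ by coprimality. So $\Gamma/\Gamma'$ is a quotient of the centraliser $P^\tau$, which consists of diagonal matrices. In particular $\Gamma/\Gamma'$ is abelian. Modulo $P$, the element $\tau$ is conjugate to its inverse. By the Schur--Zassenhaus theorem, some element of $\Gamma$ therefore inverts $\tau$. This element is antidiagonal, so it inverts $P^\tau$. Thus $\Gamma/\Gamma'$ has exponent at most $2$, which proves (1).

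\emph{Step 4: the twist.} The span of the traces of $\rho$ is closed under products, since $\tr x\tr y=\tr xy+\tr xy^{-1}$. It contains the non-zero scalar $\tr\tau$, so it is all of $\ol{\mc H}$. Hence $\ol\lambda(\tr\rho(g))\ne0$ for some $g\in\Gal(\Omega/F)$.

Let $\mf l\notin\Sigma_2$ have Frobenius $g$. By \eqref{trace}, we have $c(\xi,a)\ne0$ for some $\xi a^2$ of type $\mf l$. Let $\chi$ be the product of $\eta$ and the character of $F(\sqrt{-\xi})$. It is trivial at $\Sigma_1$, by the support condition on $\phi$. As $\nu$ is a unit at $\Sigma_2\setminus\Sigma_1$, its conductor is $\mf l$. By (W), $L(\pi\otimes\chi,\half)\ne0$. Finally, if $F(\sqrt u)\subset F_\Sigma$ then $\chi_{\mf l}(u)=\prod_w\chi_w(u)=1$. So $\mf l$ splits in $F_\Sigma$, and $g$ fixes $F_\Sigma$.
\end{proof}

\subsection{Changing the prime}
\begin{proposition}\label{even}
For every split $p$ and every tame level $K^p$, the distinguished $\pi\in\mc A(K^p)$ with $\eps(\pi)=1$ and $L(\pi,\half)=0$ form a thin set.
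\end{proposition}
\begin{proof}
Let $\mc A_0$ be the set of $\pi\in\mc A(K^p)$ which are unramified at $p$ and have root number $+1$. Let $\mc X_1,\dots,\mc X_r$ be the even families. By Corollary \ref{thin}(3), no $\mc X_i\cap\mc A_0$ is negligible. By Proposition \ref{spread}, it is therefore enough to show that $L(\pi,\half)\ne0$ outside a negligible subset of $\mc A_0$.

For each split prime $q$ not below $S$, the group $K^pK_0$ determines a tame level at $q$. We call the resulting families $q$-families. By Corollary \ref{thin}(1), a set which is thin for $p$ or for $q$ meets $\mc A_0$ in a negligible set. In particular, the even $q$-families cover $\mc A_0$ up to a negligible set.

Let $\widetilde F$ be the Galois closure of $F$. Choose $\Sigma\supset S$ which generates the class group and contains the places ramified in $\widetilde F$. Choose distinct rational primes $q_1,\dots,q_r$, not below $\Sigma$, which split completely in $F_\Sigma$. For each $i$, choose an even $q_i$-family $\mc Y_i$ such that $\mc X_i\cap\mc Y_i\cap\mc A_0$ is not negligible. By Corollary \ref{thin}(2), there is a $\pi_i\in\mc Y_i$ of parallel weight $2$ with cuspidal types above $q_i$.

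Apply Proposition \ref{twist} to $\pi_1,\dots,\pi_r$ in turn, to obtain pairs $(\Omega_i,g_i)$. At stage $i$, let $R$ consist of the places above the $q_j$ with $j\ne i$, and the places outside $\Sigma$ which ramify in $\Omega_1\cdots\Omega_{i-1}$. Then
\[\Omega_i\cap\widetilde FF_\Sigma\Omega_1\cdots\Omega_{i-1}=F_\Sigma.\]
So infinitely many primes $\mf l$ of degree one split in $\widetilde F$ and have Frobenius $g_i$ in each $\Omega_i$. Choose a large one. It lies over a split prime $\ell$. There is at most one quadratic character $\chi$ of conductor $\mf l$ which is trivial at $\Sigma$. Hence this one character is trivial above $p$ and above every $q_i$, and $L(\pi_i\otimes\chi,\half)\ne0$ for all $i$.

By Proposition \ref{spread} at $q_i$, we have $L(\pi\otimes\chi,\half)\ne0$ for some $\pi\in\mc X_i\cap\mc Y_i$. By the same proposition at $p$, this holds outside a thin subset of each $\mc X_i$. So it holds outside a negligible subset of $\mc A_0$.

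Finally, we remove the twist by working at $\ell$. Since $\chi$ is trivial at $S$, twisting by it preserves the tame level at $\ell$, and it preserves the root number of a form unramified outside $S$. By Corollary \ref{thin}(3) with $\sigma=\chi\circ\det$, each even $\ell$-family contains a non-negligible set of forms $\pi\otimes\chi$ with $\pi\in\mc A_0$. One of these has non-zero central value. By Proposition \ref{spread} with trivial character, so do all members of the family outside a thin set. The even $\ell$-families cover $\mc A_0$ up to a negligible set, so we are done.
\end{proof}

\section{Selmer ranks}\label{sec:selmer}
\subsection{Galois representations}
Fix $\mf q\in\mc P$, and let $A$ be the normalisation of $\T/\mf q$. It is a complete local domain, with maximal ideal $\mf m$. We work on an open set $U=\Spec A[1/b]\subset U_{\mf q}$, which we shrink as needed. The next lemma allows us to treat reducible residual representations.

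\begin{lemma}\label{lattice}
After shrinking $U$, there is a free $A[1/b]$-module $\mc V$ with an action of $G_{F,S}$ and with fibres $V_\pi$. There are also a complete local normal domain $A'$ over $A$, with finite residue field, and a continuous representation on a free $A'$-module $\mc L$ with $\mc L[1/b]\cong\mc V\otimes_AA'$. Each $\pi\in U$ lifts to a local homomorphism from $A'$ to the ring of integers of a finite extension of $\Q_p$.
\end{lemma}
\begin{proof}
Diagonalise a complex conjugation. As usual, the pseudorepresentation then comes from a representation over $\mathrm{Frac}\,A$ with diagonal entries in $A$. The off-diagonal entries generate non-zero fractional ideals $I$ and $J$, with $IJ\subset A$. Shrink $U$ so that $I[1/b]=J[1/b]=A[1/b]$. This gives $\mc V$. If $IJ=A$, then $I$ and $J$ are principal and we take $A'=A$.

Otherwise, conjugate by $\mathrm{diag}(z,1)$, where $z$ is a variable. This gives a representation over the graded ring $A_1=A[Iz,Jz^{-1}]$, in which $\mf m_1=(\mf m,Iz,Jz^{-1})$ is a maximal ideal. The normalisation $A_2$ of $A_1$ is graded, with degree zero part $A$. Its homogeneous elements of non-zero degree are nilpotent modulo $\mf m_1$, so it has a unique prime above $\mf m_1$. Let $A'$ be the completion at this prime. It is a normal domain, by excellence.

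At $\pi$, the valuations of $I$ and $J$ have positive sum. So we can give $z$ a value for which both $Iz$ and $Jz^{-1}$ have positive valuation. The resulting point of $A_1$ extends to $A_2$, and then to $A'$.
\end{proof}

After shrinking $U$, the modules $H^i(G_{F,S},\mc V)$ and $H^i(F_v,\mc V)$ for $v|p$ are free, and so commute with specialisation. We have $H^0(F_v,\mc V)=H^2(F_v,\mc V)=0$. The Tate pairing makes $H^1(F_v,\mc V)$ a non-degenerate quadratic space of rank two. The choices of an isotropic line $\ell_v$ at every $v|p$ form a finite \'etale cover $\widetilde U\to U$ of degree $2^d$. Shrinking again, we may assume that the fibrewise kernel of
\begin{equation}\label{selmap}
H^1(G_{F,S},\mc V)\to\bigoplus_{v|p}H^1(F_v,\mc V)/\ell_v
\end{equation}
has locally constant dimension on $\widetilde U$.

Each $\pi\in U$ gives a point $\widetilde\pi$ of $\widetilde U$, by taking $\ell_v=H^1_f(F_v,V_\pi)$. By purity, $H^1(F_w,V_\pi)=0$ for $w\nmid p$. So the kernel of \eqref{selmap} at $\widetilde\pi$ is $H^1_f(F,V_\pi)$. To locate $\widetilde\pi$ we use the following result.

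\begin{theor}[{\cite[Thm.~1.9]{BKNO}}]
Let $p$ be odd. Let $L_1,L_2$ be symplectic self-dual de Rham lattices of rank two for $G_{\Q_p}$, with a symplectic isomorphism between their reductions. Let $\mc F_i$ be the image of $H^1_f(\Q_p,L_i)$ in the cohomology of the reduction. Then $\hat\eps(L_1)\hat\eps(L_2)=(-1)^{\dim\mc F_1/(\mc F_1\cap\mc F_2)}$.
\end{theor}

Here $\hat\eps$ is $(-1)^{m-1}$ times the root number, when the Hodge--Tate weights are $m>0$ and $1-m$. By local--global compatibility, $\hat\eps(V_{\pi,v})=s_v(\pi)$.

\begin{lemma}\label{sections}
After an unramified extension of $A'$, there are maps $\beta_s:\Spec A'[1/b]\to\widetilde U$ over $U$, for $s\in\{\pm1\}^d$, with the following properties. Changing $s_v$ changes $\ell_v$ and no other line. If $y$ lifts $\pi$ as in Lemma \ref{lattice}, then $\beta_{s(\pi)}(y)=\widetilde\pi$.
\end{lemma}
\begin{proof}
Represent $R\Gamma(F_v,\mc L)$ by a minimal complex $P^0\to P^1\to P^2$ of free $A'$-modules. The cup product is induced by a bilinear form on $P^1$, which we replace by its symmetric part. This form is perfect, because its reduction is the Tate pairing on $H^1(F_v,\ol{\mc L})$. After an unramified extension, the Lagrangians of $P^1$ form two connected components over $A'$. Two Lagrangians in one fibre lie in the same component exactly when their intersection has even codimension in each.

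Over $A'[1/b]$, the preimages of the two isotropic lines of $H^1$ are Lagrangians in opposite components. So the components label the lines. At a point $y$, the cocycles with class in $H^1_f$ form a saturated Lagrangian of $P^1_y$. Its reduction is the image of $H^1_f(F_v,\mc L_y)$. By the theorem above, two points give the same component exactly when they have the same $s_v$. (Both notions are unchanged by conjugating the coefficients.) We name the two components accordingly, and this defines the $\beta_s$.
\end{proof}

\subsection{The generic rank}
\begin{proposition}\label{selmer}
Outside a thin subset of $\mc A(K^p)$, we have $\dim H^1_f(F,V_\pi)=\half(1-\eps(\pi))$.
\end{proposition}
\begin{proof}
It suffices to treat the $\pi\in U$, for each $\mf q$. As $\Spec A'[1/b]$ is connected, the kernel of \eqref{selmap} has constant dimension $r(s)$ along $\beta_s$. By Lemma \ref{sections}, $\dim H^1_f(F,V_\pi)=r(s(\pi))$. By \eqref{root}, $\eps(\pi)$ also depends only on $s(\pi)$, and it changes sign when one $s_v$ does.

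Let $s$ give root number $+1$. By Proposition \ref{even} and Corollary \ref{thin}(2), there is a $\pi_0\in U$ of parallel weight $2$, with cuspidal types above $p$, such that $s(\pi_0)=s$ and $L(\pi_0,\half)\ne0$. Adjusting the root number above $p$ and using (FH), we find a totally imaginary quadratic extension $F'/F$ over which the $L$-function of $\pi_0$ has a simple zero. We may assume that $\pi_0$ does not have complex multiplication by $F'$. The Gross--Zagier formula \cite{YZZ} and Kolyvagin's method \cite{N1} then give $\dim H^1_f(F',V_{\pi_0})=1$. So $\dim H^1_f(F,V_{\pi_0})\le1$. This dimension is even, by the parity conjecture in parallel weight $2$ \cite[Thm.~C]{N3}. Hence $r(s)=0$.

Now let $s'$ differ from $s$ at one place $v$. Every sign vector with root number $-1$ arises in this way. Relax the local condition for $V_{\pi_0}$ at $v$. By Poitou--Tate duality, the resulting Selmer group maps onto an isotropic line in $H^1(F_v,V_{\pi_0})$. Since $H^1_f(F,V_{\pi_0})=0$, the map is injective and the line is not $H^1_f(F_v,V_{\pi_0})$. So it is the other isotropic line, and $r(s')=1$.
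\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $K^p$ so that $\mc A(K^p)$ contains the forms in question. The assertions about Selmer groups follow from Proposition \ref{selmer} and Corollary \ref{thin}(1). Those about central values follow from Proposition \ref{even} and the same corollary. In part (2) we apply these at $p$. In part (1) we apply them at a split prime coprime to $\mf n$, where all the forms are distinguished.
\end{proof}

\begin{remark}\label{parity}
Parity for the exceptional forms follows from \cite{BKNO}. By Lemma \ref{dense}, any $V_\pi$ has the same semisimplified reduction as some $V_{\pi'}$ of parallel weight $2$. After extending scalars, both have lattices with semisimple reduction, and these reductions are symplectically isomorphic. By \cite[Thm.~1.10]{BKNO}, the parity conjectures for $V_\pi$ and $V_{\pi'}$ are then equivalent, and the second holds by \cite[Thm.~C]{N3}.
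\end{remark}

\section{Analytic rank one}\label{sec:one}
\subsection{Heegner points}
Let $F=\Q$. For $\pi\in\mc A(K^p)$ of weight $2$, with newform $f=\sum a_nq^n$, put
\[f^S=\sum_{(n,S)=1}a_nq^n,\qquad\Theta_\pi=\sum_{(n,S)=1}n^{-1}a_nq^n.\]
There is an integer $N'$, supported on $S\setminus\{p\}$ and independent of $\pi$, such that each $f^S$ has level $\Gamma_0(N'p^m)$ for some $m$. The series $\Theta_\pi$ is the limit of $(q\,d/dq)^{(p-1)p^i-1}f^S$. So it is a $p$-adic modular form of weight zero, that is, a function on the ordinary locus of $X_0(N')$.

Let $\mc K$ be an imaginary quadratic field in which all primes in $S$ split. Let $\Delta$ be the sum of the conjugates over $\mc K$ of a Heegner point of conductor one on $X_0(N')$. It is a $\Q_p$-rational divisor in the ordinary locus. Let $y_\pi\in A_f(\mc K)$ be the usual Heegner point on the abelian variety of $f$. The formula below is that of \cite{BDP}, extended to arbitrary level at $p$ in \cite{LZZ}. What matters for us is that a single element of $\T$ serves for both root numbers.

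\begin{lemma}\label{bdp}
There is an element $\Theta_{\mc K}\in\T$ such that, for every $\pi$ of weight $2$, the value $\Theta_{\mc K}(\pi)$ is a non-zero multiple of the $p$-adic logarithm $\log_{\omega_f}(y_\pi)$.
\end{lemma}
\begin{proof}
Let $\T_m$ be the quotient of $\T$ acting on weight $2$ cusp forms of level $K^pK_m$. For $\lambda\in\Hom_\OO(\T_m,\OO)$, the series $\sum_{(n,S)=1}n^{-1}\lambda(T_n)q^n$ lies in $\OO[[q]]$ and is a linear combination of the $\Theta_\pi$. By the $q$-expansion principle, its value on $\Delta$ lies in $\OO$. By duality this defines compatible elements of the $\T_m$. So there is a $\Theta_{\mc K}\in\T$ with $\Theta_{\mc K}(\pi)=\Theta_\pi(\Delta)$.

Embed the ordinary locus in $X_0(N'p^m)$ using the canonical subgroup, and put $\omega=f^Sdq/q$. The functions $\Theta_\pi$ and $x\mapsto\log_\omega[x-\infty]$ are analytic primitives of $\omega$ on each residue disc. So their difference is constant on each disc. Both are killed by $U_p$, the second because $U_p\omega=0$. The correspondence $U_p$ sends a point to $p$ points in a single disc, and every disc arises in this way. Hence the two functions agree. Finally, the degeneracy maps preserve Heegner divisors. Writing $f^S$ in terms of $f$, we find that $\Theta_\pi(\Delta)$ is $\log_{\omega_f}(y_\pi)$ times the inverse Euler factors at the primes of $S$, evaluated at the centre. These are non-zero.
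\end{proof}

\subsection{Passing between the root numbers}
\begin{proof}[Proof of Theorem \ref{rankone}]
Choose $K^p$ small enough for the level $N$, and let $\mf q\in\mc P$. By Proposition \ref{even} and Corollary \ref{thin}(2), there is a $\pi_0\in U_{\mf q}$ of weight $2$ with $L(\pi_0,\half)\ne0$. Let $f_0$ be its newform. By (FH), there are infinitely many $\mc K$ as above over which the $L$-function of $\pi_0$ has a simple zero. Choose one over which $A_{f_0}$ remains simple. By \cite{GZ}, the point $y_{\pi_0}$ has infinite order, so it generates a Zariski dense subgroup.

We now use the $p$-adic analytic subgroup theorem \cite{FP}, as Burungale, Skinner and Wan do in \cite{BSW}. It says that if an algebraic point has non-zero logarithm lying in a subspace defined over $\ol\Q$, then the point lies in an algebraic subgroup with Lie algebra in that subspace. Taking the subspace $\ker\omega_{f_0}$, we deduce that $\log_{\omega_{f_0}}(y_{\pi_0})\ne0$. By Lemma \ref{bdp}, $\Theta_{\mc K}\notin\mf q$.

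We do this for each $\mf q$. Outside a thin set, every $\pi$ of weight $2$ then has a Heegner point of infinite order over one of the chosen fields. By \cite{GZ} it has analytic rank at most one. By \cite{GZ,KL}, the ratio $r_\pi=\rk A_f(\Q)/\dim A_f$ equals the analytic rank, and the Tate--Shafarevich group of $A_f$ is finite. This gives Conjecture \ref{BK} at every prime. By Corollary \ref{thin}(1), there are $O(p^{n/2})$ exceptions of level dividing $Np^n$.

The rank of $J_0(Np^n)(\Q)$ is the sum of the $r_\pi$, counted with their multiplicities as oldforms. We have $r_\pi\le\dim H^1(G_{\Q,S},V_\pi)$, which is bounded because there are finitely many semisimple residual representations. So the exceptions contribute $O(\sum_{m\le n}(n-m+1)p^{m/2})=O(p^{n/2})$. The other forms contribute $1$ or $0$ according to the root number. The dimension has order $p^n$, and the root numbers are equidistributed by the trace formula for the Fricke involution. The asymptotic follows.
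\end{proof}

\end{document}
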